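\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}
\title[Distinct Products and the K\'ezdy--Snevily Conjecture]
{Distinct Products in Arbitrary Groups and the K\'ezdy--Snevily Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any group, and let $p(G)$ be the least order of a nontrivial
finite subgroup of $G$. Let $a_1,\ldots,a_k\in G$ be distinct and let
$b_1,\ldots,b_k\in G$ be arbitrary, where $k\le p(G)$. We prove that
$a_1b_{\pi(1)},\ldots,a_kb_{\pi(k)}$ are distinct for some permutation
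$\pi$, apart from one explicit family of exceptions with $k=p(G)$. Thus the
Dasgupta--K\'arolyi--Serra--Szegedy conjecture, recently proved for finite
abelian groups by Hao and Ning, holds in every group. When $a_i=a^i$, we
show that it suffices for $k$ to be smaller than the order of $a$; this
settles the K\'ezdy--Snevily conjecture on distinct sums modulo $n$. We
also conjecture that in an abelian group it suffices for
$\{a_1,\ldots,a_k\}$ to contain no coset of a nontrivial subgroup, and we
prove several cases of this. The main tools are a topological argument of
Sperner type and an exchange procedure of M. Hall.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a multiplicatively written group with identity $e$. We say that
a $k$-subset $A=\{a_1,\ldots,a_k\}$ of $G$ can be {\it matched} with a
sequence $b_1,\ldots,b_k$ of elements of $G$ if the products
$a_1b_{\pi(1)},\ldots,a_kb_{\pi(k)}$ are distinct for some $\pi$ in the
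symmetric group $S_k$. Throughout the paper, a sequence may have repeated
terms. The subject goes back to a theorem from 1952.

\begin{Theorem}{\rm (Hall \cite{hall})}\label{hall}
An abelian group $G$ of order $k$ can be matched with
$b_1,\ldots,b_k\in G$ if and only if $b_1\cdots b_k=e$.
\end{Theorem}

In 1999, H. S. Snevily \cite{snevily} conjectured that in an abelian group
of odd order any $k$-subset can be matched with any $k$ distinct elements.
This was proved by B. Arsovski \cite{ars} in 2011. Sequences with
repetitions turned out to be harder. N. Alon \cite{alon} showed that
repetitions do no harm if $G$ has prime order $p>k$, and S. Dasgupta,
G. K\'arolyi, O. Serra and B. Szegedy \cite{das} did the same for cyclic
and elementary abelian $p$-groups with $p>k$. The latter authors asked for
the following generalization.

\begin{Conjecture}{\rm (The DKSS Conjecture)}\label{dkss}
If $G$ is a finite abelian group and every prime divisor of $|G|$ exceeds
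$k$, then every $k$-subset of $G$ can be matched with every sequence
$b_1,\ldots,b_k\in G$.
\end{Conjecture}

W. D. Gao and D. J. Wang \cite{gao} treated abelian $p$-groups with
$k<\sqrt{2p}$. By means of exterior algebras and characters, T. Feng,
Z.-W. Sun and Q. Xiang obtained a result which covers all abelian
$p$-groups.

\begin{Theorem}{\rm (Feng--Sun--Xiang \cite[Theorem 1.6]{fsx})}\label{fsx}
Let $H$ be a nontrivial subgroup of a finite abelian group $G$. Assume
that the least prime divisor of $|H|$ exceeds $k$ and that all its other
prime divisors exceed $k!$. Then a $k$-subset $A$ of $G$ can be matched
with $b_1,\ldots,b_k\in G$ whenever $A\subseteq H$ or
$\{b_1,\ldots,b_k\}\subseteq H$.
\end{Theorem}

There were two advances in 2026. Z.-W. Sun and L. Zhao \cite{sunzhao}
proved the assertion of Conjecture \ref{dkss} for all finite $p$-groups,
abelian or not. Then Y. Hao and B. Ning \cite{haoning} proved Conjecture
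\ref{dkss} itself, by combining the character criterion of \cite{fsx} with
an uncertainty inequality and a switching argument.

We shall show that neither commutativity nor finiteness of $G$ is needed,
and we shall also treat values of $k$ beyond the range of Conjecture
\ref{dkss}.

\begin{Definition}
For a group $G$, let $p(G)$ denote the least order of a nontrivial finite
subgroup of $G$, with $p(G)=\infty$ if there is no such subgroup. A finite
subset of $G$ is {\it coset-free} if it contains no left coset of a
nontrivial subgroup of $G$.
\end{Definition}

If $p(G)$ is finite then it is a prime, and if $1<|G|<\infty$ then it is
the least prime divisor of $|G|$. Our first main result reads as follows.

\begin{Theorem}\label{main}
Let $G$ be any group and let $k\le p(G)$ be a positive integer. Let $A$ be
a $k$-subset of $G$ and let $b_1,\ldots,b_k\in G$. Then $A$ fails to be
matched with $b_1,\ldots,b_k$ if and only if $k=p(G)$ and $A$ is a left
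coset of a subgroup $P$ such that
$$b_jb_1^{-1}\in P\quad(j=1,\ldots,k)\qquad\mbox{and}\qquad
\prod_{j=1}^k(b_jb_1^{-1})\ne e.$$
\end{Theorem}

The next consequence contains Theorem \ref{fsx} and the results of
\cite{haoning} and \cite{sunzhao} just quoted. In a torsion-free group it
applies to every $k$.

\begin{Corollary}\label{cor}
Let $H$ be a subgroup of an arbitrary group $G$, and let $k<p(H)$. Then a
$k$-subset $A$ of $G$ can be matched with $b_1,\ldots,b_k\in G$ whenever
$A\subseteq H$ or $\{b_1,\ldots,b_k\}\subseteq H$.
\end{Corollary}

The exception in Theorem \ref{main} cannot occur if $p(G)$ is odd and the
$b_j$ are distinct. So Snevily's conjecture extends to nonabelian groups
of odd order for $k\le p(G)$, a case aimed at by G. K\'os, T. M\'esz\'aros
and L. R\'onyai \cite[Section 5]{kmr}.

When $A$ is a progression, the restriction on $k$ is expected to be far
weaker. The following conjecture was posed in \cite{snevily} and restated
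by A. E. K\'ezdy and Snevily \cite{ks}.

\begin{Conjecture}{\rm (The K\'ezdy--Snevily Conjecture)}\label{ksconj}
Let $k<n$ be positive integers. For any integers $m_1,\ldots,m_k$, there
is a $\pi\in S_k$ such that $1+m_{\pi(1)},\ldots,k+m_{\pi(k)}$ are
pairwise incongruent modulo $n$.
\end{Conjecture}

This is known for $k=n-1$ by Theorem \ref{hall}, for prime $n$ by
\cite{alon}, and for $2k\le n+1$ by \cite{ks}; see also
\cite[Corollary 1.8]{fsx}. The general case is listed as an open problem
by A. M\"uyesser and A. Pokrovskiy \cite[Problem 7.5]{mp}. Our second main
result settles it.

\begin{Theorem}\label{ks}
Conjecture $\ref{ksconj}$ is true. More generally, if $a$ is an element of
a group $G$ whose order (finite or infinite) exceeds $k$, then
$\{a,a^2,\ldots,a^k\}$ can be matched with every sequence
$b_1,\ldots,b_k\in G$.
\end{Theorem}

The only obstruction in Theorem \ref{main} comes from a coset. This
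suggests a statement in which $k$ is not restricted at all.

\begin{Conjecture}\label{free}
A coset-free $k$-subset of an abelian group $G$ can be matched with every
sequence $b_1,\ldots,b_k\in G$.
\end{Conjecture}

It would not be enough to assume that $A$ is not a union of cosets of a
nontrivial subgroup. Indeed, if $h$ has finite order at least $3$ and
$x\notin\langle h\rangle$, then Theorem \ref{hall} shows that
$\langle h\rangle\cup\{x\}$ cannot be matched with $h,h,e,\ldots,e$.

We have not been able to prove Conjecture \ref{free} in general. Besides
the cases contained in Theorems \ref{main} and \ref{ks}, we obtain the
following ones.

\begin{Theorem}\label{cases}
Let $A$ be a coset-free $k$-subset of an abelian group $G$, let
$b_1,\ldots,b_k\in G$, and put $B=\{b_1,\ldots,b_k\}$. Then $A$ can be
matched with $b_1,\ldots,b_k$ under any one of the following conditions.

{\rm (i)} $|G|=p_1p_2\cdots p_r$, where $r\ge2$ and
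$p_1\le p_2\le\cdots\le p_r$ are primes, and $k+|B|\le p_1+p_2+1$.

{\rm (ii)} $|A\cap xH|+|B\cap yH|\le|H|+1$ for all finite subgroups $H$ of
$G$ and all $x,y\in G$.

{\rm (iii)} Every nonempty $Z\subseteq A$ has an element $z$ such that the
only solution of $uv=z^2$ with $u,v\in Z$ is $u=v=z$.

{\rm (iv)} $G$ has exponent at most $4$.
\end{Theorem}

Note that in (i) the number $k$ may be arbitrarily large compared with
$p(G)=p_1$, and that (ii)--(iv) involve no bound on $k$.

Section 2 is devoted to a topological proposition which takes the place of
characters in our approach. Theorem \ref{main}, Corollary \ref{cor} and
the first two parts of Theorem \ref{cases} are deduced from it in
Section 3; the results of \cite{fsx,haoning,sunzhao} are not used.
Section 4, which can be read independently, contains the proofs of Theorem
\ref{ks} and of the last two parts of Theorem \ref{cases}.

\section{An Auxiliary Proposition of Sperner Type}

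\begin{Definition}
A pair $(A,B)$ of finite nonempty subsets of a group is {\it expanding} if
$$|XY|\ge|X|+|Y|-1$$
for all nonempty $X\subseteq A$ and $Y\subseteq B$, where
$XY=\{xy:x\in X,\ y\in Y\}$.
\end{Definition}

The right-hand side exceeds by one the dimension of the product of two
simplices with vertex sets $X$ and $Y$. To exploit this we extend a map
face by face into a highly connected complex. This technique is familiar
from the topological versions of the marriage theorem due to R. Aharoni
and P. Haxell \cite{ah} and R. Meshulam \cite{mesh}.

We need a standard fact (see \cite[Section 4.4]{mat}): the join of $n$
nonempty finite discrete spaces is $(n-2)$-connected. In other words, for
$1\le d\le n-1$, every continuous map from the boundary of a
$d$-dimensional ball to this join extends continuously to the ball. We
also need the following well-known form of Sperner's lemma.

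\begin{Lemma}\label{onto}
Let $\Pi$ be a convex polytope, and let $h:\Pi\to\Pi$ be a continuous map
with $h(F)\subseteq F$ for every face $F$. Then $h(\Pi)$ contains the
relative interior of $\Pi$.
\end{Lemma}

\begin{proof}
We may assume that $\dim\Pi\ge1$. As the faces are convex, the
straight-line homotopy between $h|_{\partial\Pi}$ and the identity stays
in $\partial\Pi$. If $h$ missed an interior point, then $h$ followed by
the radial projection from that point would extend $h|_{\partial\Pi}$ to a
map $\Pi\to\partial\Pi$. The identity map of the sphere $\partial\Pi$
would then be null-homotopic, which is false.
\end{proof}

In the next proposition both sequences may have repeated terms. Its
conclusion was conjectured in \cite[Conjecture 11]{kmr} for all sequences
of length $k\le p$ in a group of prime order $p$. We obtain it under a
different hypothesis.

\begin{Proposition}\label{prop}
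Let $a_1,\ldots,a_k$ and $b_1,\ldots,b_k$ be sequences in a group, and put
$A=\{a_1,\ldots,a_k\}$ and $B=\{b_1,\ldots,b_k\}$. If $(A,B)$ is
expanding, then there is a $\pi\in S_k$ such that
$$a_ib_{\pi(i)}=a_jb_{\pi(j)}\quad\Longrightarrow\quad
a_i=a_j\ \mbox{ and }\ b_{\pi(i)}=b_{\pi(j)}.$$
\end{Proposition}

\begin{proof}
Let $\mu(a)$ and $\nu(b)$ be the multiplicities of $a\in A$ and $b\in B$
in the respective sequences. Call a nonnegative real matrix
$(w_{ab})_{a\in A,\,b\in B}$ {\it rainbow} if the map $(a,b)\mapsto ab$ is
injective on its support. It suffices to find a rainbow integer matrix
with row sums $\mu(a)$ and column sums $\nu(b)$, for we may then pair
$w_{ab}$ copies of $a$ with $w_{ab}$ copies of $b$.

For nonempty $X\subseteq A$, let $\Delta_X\subseteq\mathbb R^A$ be the
simplex of probability vectors supported in $X$, and define
$\Delta_Y\subseteq\mathbb R^B$ likewise for nonempty $Y\subseteq B$. The
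nonempty faces of $\Pi=\Delta_A\times\Delta_B$ are the sets
$F=\Delta_X\times\Delta_Y$. For such a face, let $R_F$ be the space of
rainbow matrices supported in $X\times Y$ whose entries add up to $1$.
Clearly $R_{F'}\subseteq R_F$ if $F'\subseteq F$. Moreover, $R_F$ is the
join of the nonempty discrete spaces
$$\{(a,b)\in X\times Y:\ ab=c\}\qquad(c\in XY),$$
and the number of these spaces is
\begin{equation}\label{dim}
|XY|\ge|X|+|Y|-1=\dim F+1.
\end{equation}

We construct a continuous map $f:\Pi\to R_\Pi$ with $f(F)\subseteq R_F$
for all $F$, by induction on the dimension of the faces. If $F$ is a
vertex, then $R_F$ is a single point. If $\dim F\ge1$ and $f$ is defined
on all faces of smaller dimension, then $f(\partial F)\subseteq R_F$. By
\eqref{dim} and the connectivity of joins, $f|_{\partial F}$ extends to a
map $F\to R_F$. This completes the construction.

Let $\rho:R_\Pi\to\Pi$ send a matrix to its vectors of row sums and column
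sums. Then $\rho(R_F)\subseteq F$, so Lemma \ref{onto} applies to
$\rho\circ f$. Hence the interior point $(\mu/k,\nu/k)$ lies in the image
of $\rho$. Multiplying by $k$, we get a rainbow real matrix with the
required row and column sums.

Finally, regard the nonintegral entries of this matrix as the edges of a
bipartite graph on the rows and columns. No vertex has degree one, so the
graph has a cycle unless it has no edges. Alternately add and subtract
$\varepsilon$ along such a cycle, where $\varepsilon>0$ is the least
number which makes one of these entries integral. The line sums are
unchanged, the entries stay nonnegative, and the support does not grow.
After finitely many such steps the matrix is integral.
\end{proof}

\section{Proofs of Theorem \ref{main}, Corollary \ref{cor} and Theorem
\ref{cases}{\rm (i)--(ii)}}

We begin with Alon's theorem, in a form which allows forbidden values. The
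proof is that of \cite{alon}.

\begin{Lemma}\label{alon}
Let $P$ be a group of prime order $q$, and let $u_1,\ldots,u_t\in P$ with
$1\le t<q$. If $S,F\subseteq P$ and $|S|\ge t+|F|$, then there are
distinct $x_1,\ldots,x_t\in S$ such that $x_1u_1,\ldots,x_tu_t$ are
distinct and lie outside $F$.
\end{Lemma}

\begin{proof}
Identify $P$ with the additive group of $\mathbb F_q$. Each of the sets
$T_i=S\setminus(F-u_i)$ has at least $t$ elements. The polynomial
$$\prod_{1\le i<j\le t}(x_j-x_i)(x_j+u_j-x_i-u_i)$$
has degree $t(t-1)$, and its part of top degree is the square of the
Vandermonde determinant. So the coefficient of $(x_1\cdots x_t)^{t-1}$ is
$(-1)^{t(t-1)/2}t!\ne0$. By the Combinatorial Nullstellensatz
\cite[Theorem 1.2]{alon0}, a polynomial of degree $\sum_id_i$ in which
$\prod_ix_i^{d_i}$ has a nonzero coefficient cannot vanish on
$\prod_iT_i$ if $|T_i|>d_i$ for all $i$. The lemma follows.
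\end{proof}

The idea of lifting a permutation from a quotient, as in the next lemma,
is taken from \cite[Section 5]{kmr}.

\begin{Lemma}\label{lift}
Let $P$ be a normal subgroup of prime order of a group $N$. Let $A$ be a
$k$-subset of $N$ containing no coset of $P$, and let
$b_1,\ldots,b_k\in N$. If the images of $A$ and $\{b_1,\ldots,b_k\}$ in
$N/P$ form an expanding pair, then $A$ can be matched with
$b_1,\ldots,b_k$.
\end{Lemma}

\begin{proof}
Pair the elements of $A$ with the terms $b_j$ by applying Proposition
\ref{prop} in $N/P$, and sort the pairs into classes according to the
coset of $P$ containing their product. A class of $t$ pairs involves
elements $gv_1,\ldots,gv_t$ of $A$ from a single coset $gP$, and terms
$u_1h,\ldots,u_th$ from a single coset $Ph$. We have $t<|P|$ since
$gP\not\subseteq A$. By Lemma \ref{alon} with $S=\{v_1,\ldots,v_t\}$ and
$F=\emptyset$, there is an ordering $x_1,\ldots,x_t$ of $S$ for which the
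elements $gx_iu_ih$ of $gPh$ are distinct. Rearranging every class in this
way gives the result.
\end{proof}

Next we describe the pairs with a small product set. The argument is
Y.~O. Hamidoune's method of atoms \cite{ham}; we give it in full so as to
cover infinite groups as well.

\begin{Lemma}\label{atom}
Let $X$ and $Y$ be finite nonempty subsets of a group $G$ with
$|Y|\le p(G)$ and $|XY|\le|X|+|Y|-2$. Let $y\in Y$ and
$H=\langle Yy^{-1}\rangle$. Then $H$ is finite and nontrivial, and
$XY=XHy$.
\end{Lemma}

\begin{proof}
Replacing $Y$ by $Yy^{-1}$, we may assume that $y=e$. Since $|XY|\ge|X|$,
we have $|Y|\ge2$, so $H$ is nontrivial. Call $(S,Z)$ {\it admissible} if
$Z\in\{Y,Y^{-1}\}$ and $S$ is a finite nonempty subset of $H$ with
$SZ\ne H$. We claim that
\begin{equation}\label{kappa}
|SZ|-|S|\ge|Y|-1\quad\mbox{for every admissible }(S,Z).
\end{equation}

Suppose that admissible pairs exist, and let $\kappa$ be the minimum of
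$|SZ|-|S|$ over them. Among the pairs attaining $\kappa$, choose $(S,Z)$
with $|S|$ least. After a left translation we have $e\in S$. We first
check that
\begin{equation}\label{room}
2|S|+\kappa\le|H|.
\end{equation}
This is clear for infinite $H$. If $H$ is finite, put $S^*=H\setminus SZ$.
Then $S^*Z^{-1}$ is disjoint from $S$, so $(S^*,Z^{-1})$ is admissible and
$$|S^*Z^{-1}|-|S^*|\le|H|-|S|-|S^*|=\kappa.$$
Hence $|S^*|\ge|S|$, which is \eqref{room}.

Let $g\in S$, and put $I=S\cap gS$ and $U=S\cup gS$. Then
$$|IZ|+|UZ|\le|SZ|+|gSZ|=|I|+|U|+2\kappa.$$
As $g\in I$, the pair $(I,Z)$ is admissible, and so $|IZ|\ge|I|+\kappa$.
Therefore $|UZ|\le|U|+\kappa<2|S|+\kappa\le|H|$. Thus $(U,Z)$ is also
admissible, whence $|UZ|\ge|U|+\kappa$ and $|IZ|=|I|+\kappa$. The choice
of $S$ forces $I=S$, that is, $gS=S$. So $S$ is a finite subgroup of $H$.
If $S=\{e\}$, then $\kappa=|Y|-1$. Otherwise, note that $S\ne H$, that $Z$
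generates $H$, and that $e\in Z$. It follows that $SZ$ contains at least
two right cosets of $S$, and $\kappa\ge|S|\ge p(G)\ge|Y|$. This proves
\eqref{kappa}.

Now split $X$ into its nonempty intersections $X_i$ with the left cosets
$x_iH$. The sets $X_iY\subseteq x_iH$ are disjoint, and
$|X_iY|\ge|X_i|$. If $X_iY\ne x_iH$ for some $i$, then \eqref{kappa}
applied to $(x_i^{-1}X_i,Y)$ gives $|XY|\ge|X|+|Y|-1$, a contradiction.
Hence $XY=XH$, and in particular $H$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $p=p(G)$ and $B=\{b_1,\ldots,b_k\}$.

\medskip
{\it Case} 1. $A$ is not coset-free.

Since $k\le p$, we have $k=p$ and $A=xP$ for a subgroup $P$ of order $p$.
If $B\subseteq Pb_1$, then the assertion is Theorem \ref{hall} for the
group $P$ and the terms $b_jb_1^{-1}$. Otherwise every right coset $Py$
contains fewer than $p$ terms of the sequence. Split $A$ into parts, one
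for each right coset meeting $B$, whose sizes are these numbers of terms.
By Lemma \ref{alon}, the part belonging to $Py$ can be matched with the
terms in $Py$. The resulting products lie in $xPy$, and these sets are
disjoint for different cosets $Py$. So $A$ can be matched with
$b_1,\ldots,b_k$.

\medskip
{\it Case} 2. $A$ is coset-free.

We must show that $A$ can be matched with $b_1,\ldots,b_k$. If $(A,B)$ is
expanding, this follows from Proposition \ref{prop}. So let
$X\subseteq A$ and $Y\subseteq B$ be nonempty sets with
$|XY|\le|X|+|Y|-2$. By Lemma \ref{atom}, there are a nontrivial finite
subgroup $P$ and an element $y$ with $Y\subseteq Py$ and $XY=XPy$. Put
$q=|P|$. Then $p$ is finite, and
$$p\le q\le|XP|=|XY|\le2k-2<2p.$$
Hence $XP$ is a single coset $xP$. Also $q$ is a prime, because all its
prime divisors are at least $p$. Replacing $A$ by $x^{-1}A$ and each $b_j$
by $b_jy^{-1}$, we may assume that the sets $A_0=A\cap P$ and
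$B_0=B\cap P$ satisfy
\begin{equation}\label{big}
|A_0|+|B_0|\ge q+2\ge k+2.
\end{equation}

Let $N$ be the normalizer of $P$ in $G$. Let $L_1,\ldots,L_r$ be the left
cosets of $P$ which meet $A\setminus N$, and put $m_i=|A\cap L_i|$. Let
$R_1,\ldots,R_s$ be the right cosets of $P$ which meet $B\setminus N$, and
let $n_j$ be the number of terms of the sequence lying in $R_j$. (We allow
$r=0$ or $s=0$.) All these cosets are disjoint from $N$. By \eqref{big},
\begin{equation}\label{slack}
\sum_{i=1}^rm_i\le k-|A_0|\le|B_0|-2,\qquad
\sum_{j=1}^sn_j\le k-|B_0|\le|A_0|-2.
\end{equation}
In particular, all the $m_i$ and $n_j$ are smaller than $q$. If
$g\in L_i\cap R_j$, then $L_i\cap R_j=g(P\cap g^{-1}Pg)=\{g\}$, since
$g\notin N$ and $q$ is prime. Thus
\begin{equation}\label{cross}
|L_i\cap R_j|\le1\quad\mbox{for all }i\mbox{ and }j.
\end{equation}
We build the matching in three steps.

First we pair the elements of $A\setminus N$ with distinct elements of
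$B_0$, using one term of the sequence for each value chosen. We treat the
cosets in the order $L_r,L_{r-1},\ldots,L_1$. When $L_i=gP$ is reached,
the set $S$ of values in $B_0$ not yet chosen satisfies
$$|S|=|B_0|-\sum_{l>i}m_l\ge2+\sum_{l\le i}m_l>m_i+i$$
by \eqref{slack}. By \eqref{cross}, the set
$$F=\{w\in P:\ gw\in R_j\mbox{ for some }j\le\min(i,s)\}$$
has at most $i$ elements. Apply Lemma \ref{alon} to $S$, $F$ and the
elements of $g^{-1}(A\cap L_i)$. It pairs $A\cap L_i$ with distinct
members of $S$, in such a way that the products are distinct elements of
$L_i$ which lie in no $R_j$ with $j\le i$.

Second, we pair the terms outside $N$ with distinct elements of $A_0$,
treating the cosets in the order $R_s,R_{s-1},\ldots,R_1$. When $R_j=Ph$
is reached, more than $n_j+j$ elements of $A_0$ are still unused by
\eqref{slack}, and at most $j$ elements $w\in P$ satisfy $wh\in L_i$ for
some $i\le j$. Write the terms in $R_j$ as $u_1h,\ldots,u_{n_j}h$ and
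apply Lemma \ref{alon} to $u_1,\ldots,u_{n_j}$. We obtain products which
are distinct elements of $R_j$ and lie in no $L_i$ with $i\le j$.

A product in $L_i$ from the first step differs from a product in $R_j$
from the second step: this is ensured by the first step if $j\le i$, and
by the second if $i\le j$. So all the products formed so far are distinct,
and they lie outside $N$.

Third, consider the remaining elements of $A$ and the remaining terms.
They are equal in number, this number is positive by \eqref{slack}, and
they all lie in $N$. Let $\bar A$ and $\bar B$ be their images in $N/P$.
As $A_0$ and $B_0$ map to the identity, \eqref{big} gives
$$|\bar A|+|\bar B|\le(k-|A_0|+1)+(k-|B_0|+1)\le2k-q\le p.$$
A finite subgroup of $N/P$ has a finite preimage in $G$, so
$p(N/P)\ge p$ by Cauchy's theorem. If $(\bar A,\bar B)$ were not
expanding, Lemma \ref{atom} would therefore give a product set with at
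least $p$ and at most $p-2$ elements. So $(\bar A,\bar B)$ is expanding.
By Lemma \ref{lift}, the remaining elements can be matched with the
remaining terms. These last products lie in $N$, and hence differ from the
earlier ones. This finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that $A\subseteq H$. Group the terms $b_j$ according to their
right cosets $Hy$, and split $A$ into parts of the corresponding sizes. By
Theorem \ref{main} for the group $H$, each part can be matched with the
corresponding terms $b_jy^{-1}$, and hence with the $b_j$ themselves.
Products from different parts lie in different right cosets of $H$.

If all the $b_j$ lie in $H$, split $A$ according to the left cosets $xH$
and split the sequence into parts of the corresponding sizes. Then apply
Theorem \ref{main} to each set $x^{-1}A\cap H$ in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cases}{\rm (i)--(ii)}]
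Let $X$ and $Y$ be finite nonempty subsets of an abelian group, and let
$H$ be the (finite) stabilizer of $XY$. Kneser's theorem (see
\cite[Theorem 5.5]{tv}) states that $|XY|\ge|XH|+|YH|-|H|$. If
$|XY|\le|X|+|Y|-2$, it follows that
$|XH\setminus X|+|YH\setminus Y|\le|H|-2$. Consequently, whenever a pair
$(A,B)$ in an abelian group is not expanding, there are a finite subgroup
$H$ and elements $x,y$ with
\begin{equation}\label{kneser}
|A\cap xH|+|B\cap yH|\ge|H|+2.
\end{equation}
Any such $H$ satisfies $2\le|H|\le|A|+|B|-2$. Under condition (ii) the
pair $(A,B)$ is therefore expanding, and Proposition \ref{prop} applies.

Now assume (i). By (ii), we may suppose that \eqref{kneser} holds for some
$H,x,y$. Then $2\le|H|\le p_1+p_2-1<p_1p_2$, so $q=|H|$ is a prime. By
\eqref{kneser}, the images of $A$ and $B$ in $G/H$ satisfy
$$|\bar A|+|\bar B|\le k+|B|-q\le p_1+p_2+1-q.$$
If $(\bar A,\bar B)$ were not expanding, then by the first paragraph $G/H$
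would have a nontrivial subgroup of order at most $p_1+p_2-1-q$. A prime
divisor $q'$ of this order would satisfy $qq'\mid|G|$ and
$q+q'<p_1+p_2$, which is impossible. So $(\bar A,\bar B)$ is expanding,
and Lemma \ref{lift} applies because $A$ is coset-free.
\end{proof}

\section{Proofs of Theorem \ref{ks} and Theorem
\ref{cases}{\rm (iii)--(iv)}}

In this section abelian groups are written additively. Let
$b_1,\ldots,b_m$ be a sequence in an abelian group $G$, where $m\ge0$. A
pair $(X,C)$ of $m$-subsets of $G$ is {\it feasible} for this sequence if
there is an ordering $x_1,\ldots,x_m$ of $X$ with
$C=\{x_1+b_1,\ldots,x_m+b_m\}$.

The next lemma is the exchange procedure from Hall's proof of Theorem
\ref{hall}. What matters for us is that it never leaves the set
$X\cup\{u,v\}$, and that it keeps all the old sums.

\begin{Lemma}\label{chain}
Let $(X,C)$ be feasible for $b_1,\ldots,b_m$. Let $u,v\in G\setminus X$ be
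distinct, let $b\in G$, and put $\sigma=u+v+b$. Then there is a
$w\in X\cup\{v\}$ such that $\sigma-w\notin C$ and
$$\big((X\cup\{u,v\})\setminus\{w\},\ C\cup\{\sigma-w\}\big)$$
is feasible for $b_1,\ldots,b_m,b$.
\end{Lemma}

\begin{proof}
Let $\phi:C\to X$ be the bijection $x_i+b_i\mapsto x_i$. Put $w_0=u$ and
$w_1=v$. For $j\ge1$, define $w_{j+1}=\phi(\sigma-w_j)$ as long as
$\sigma-w_j\in C$. The partial map $w\mapsto\phi(\sigma-w)$ is injective,
and its image contains neither $u$ nor $v$. So $w_0,w_1,w_2,\ldots$ are
distinct, and the process stops at some $t\ge1$ with
$\sigma-w_t\notin C$.

Put $\beta_j=\sigma-w_j-w_{j+1}$ for $0\le j<t$. Then $\beta_0=b$, while
for $1\le j<t$ the element $\beta_j$ is the term paired with $w_{j+1}$ in
the given ordering, their sum being $\sigma-w_j$. Now pair $\beta_j$ with
$w_j$ for $0\le j<t$, and keep all the other pairs. The elements
$w_2,\ldots,w_t$ are thereby replaced by $w_0,\ldots,w_{t-1}$, and the
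sums $\sigma-w_1,\ldots,\sigma-w_{t-1}$ are replaced by
$\sigma-w_1,\ldots,\sigma-w_t$. Thus $w=w_t$ has the required properties.
\end{proof}

\begin{Lemma}\label{exchange}
Let $U$ be an $(m+1)$-subset of an abelian group $G$, and fix
$b_1,\ldots,b_m\in G$.

{\rm (i)} There are $y\in U$ and $C\subseteq G$ such that
$(U\setminus\{y\},C)$ is feasible for $b_1,\ldots,b_m$.

{\rm (ii)} For any such $y$ and $C$, and for any $c\in C$, there is an
$x\in U\setminus\{y\}$ such that
$$\big(U\setminus\{x\},\ (C\setminus\{c\})\cup\{c+y-x\}\big)$$
is also feasible for $b_1,\ldots,b_m$.
\end{Lemma}

\begin{proof}
(i) Start from $(\emptyset,\emptyset)$ and apply Lemma \ref{chain} $m$
times. Before each step at least two elements of $U$ are unused, and we
take $u$ and $v$ among them.

(ii) Let $c=v+b_i$ in an ordering which witnesses feasibility. Then
$(U\setminus\{y,v\},C\setminus\{c\})$ is feasible for the sequence with
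the term $b_i$ deleted. Apply Lemma \ref{chain} with $u=y$ and $b=b_i$, so
that $\sigma=c+y$, and take $x=w$.
\end{proof}

In part (ii) we may choose $c$, but we have no control over $x$. In each
of the two proofs below, we choose $c$ so that a suitable quantity
improves whatever $x$ turns out to be.

\begin{proof}[Proof of Theorem \ref{ks}]
We first prove Conjecture \ref{ksconj}. Since $k<n$, we may identify
$U=\{0,1,\ldots,k\}$ with a $(k+1)$-subset of $\mathbb Z/n\mathbb Z$. By a
{\it state} we mean a pair $(y,C)$, where $y\in U$ and $C$ is a set of $k$
{\it integers}, pairwise incongruent modulo $n$, such that
$(U\setminus\{y\},\,C\bmod n)$ is feasible for the residues of
$m_1,\ldots,m_k$. States exist by Lemma \ref{exchange}(i). Define
$$E(C)=\sum_{\substack{c,c'\in C\\ c<c'}}(c'-c)\qquad\mbox{and}\qquad
g(y)=\sum_{i=0}^{k-1}|y-i|.$$
The integers $E(C)-g(y)$ are bounded below, so there is a state $(y,C)$
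for which $E(C)-g(y)$ is least. We claim that $y=k$.

Suppose that $y\le k-1$, and list the elements of $C$ as
$c_0>c_1>\cdots>c_{k-1}$. Apply Lemma \ref{exchange}(ii) to the residue of
$c_y$. We obtain $x\in U\setminus\{y\}$ such that $(x,C')$ is a state,
where
$$C'=(C\setminus\{c_y\})\cup\{c_y+d\}\quad\mbox{and}\quad
d=y-x\in\mathbb Z.$$
By the triangle inequality, the function $h(t)=|t-d|-|t|$ is nonincreasing
for $t\ge0$ and nondecreasing for $t\le0$. As the $c_i$ are distinct
integers,
$$c_i-c_y\ge y-i>0\ \mbox{ if }i<y,\qquad
c_i-c_y\le y-i<0\ \mbox{ if }i>y.$$
In both cases $h(c_i-c_y)\le h(y-i)=|x-i|-|y-i|$. Summing over all
$i\in\{0,\ldots,k-1\}\setminus\{y\}$, we get
$$E(C')-E(C)=\sum_{i\ne y}h(c_i-c_y)\le g(x)-|x-y|-g(y).$$
Therefore
\begin{equation}\label{drop}
E(C')-g(x)\le E(C)-g(y)-|x-y|<E(C)-g(y),
\end{equation}
contrary to the choice of $(y,C)$.

Thus $y=k$, which means that the numbers $(i-1)+m_{\pi(i)}$
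$(i=1,\ldots,k)$ are pairwise incongruent modulo $n$ for some
$\pi\in S_k$. Adding $1$ to each of them proves Conjecture \ref{ksconj}.

For the general statement, fix representatives of the right cosets of
$\langle a\rangle$ in $G$, and write $b_j=a^{m_j}y_j$, where
$m_j\in\mathbb Z$ and $y_j$ is one of the representatives. There is a
$\pi\in S_k$ for which the powers $a^{i+m_{\pi(i)}}$ are distinct. This
has just been proved if $a$ has finite order, and otherwise it suffices to
put the $m_j$ in nondecreasing order. Then the elements
$a^ib_{\pi(i)}=a^{i+m_{\pi(i)}}y_{\pi(i)}$ are distinct as well.
\end{proof}

\begin{Remark}
The proof is constructive. If we start from a state with
$C\subseteq\{0,\ldots,n-1\}$, then by \eqref{drop} a state with $y=k$ is
reached after at most $k^2n$ exchanges, each of which changes at most $k$
pairs.
\end{Remark}

\begin{proof}[Proof of Theorem \ref{cases}{\rm (iii)--(iv)}]
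Assume (iii). By removing elements from $A$ one at a time, we can number
them $a_1,\ldots,a_k$ so that, for each $i$, the only solution of
$u+v=2a_i$ in $\{a_i,\ldots,a_k\}$ is $u=v=a_i$. Put
$\omega(a_i)=3^{k-i}$, and put $\omega(z)=3^k$ for $z\in G\setminus A$. If
$y=a_i$ and $x\ne y$, then at least one of $x$ and $2y-x$ lies outside
$\{a_i,\ldots,a_k\}$, and so has weight at least $3\omega(y)$. Hence
\begin{equation}\label{convex}
\omega(x)+\omega(2y-x)>2\omega(y)\qquad(y\in A,\ x\ne y).
\end{equation}

Translating the sequence, we may assume that $b_k=0$. By Lemma
\ref{exchange}(i), there are $y\in A$ and $C$ such that
$(A\setminus\{y\},C)$ is feasible for $b_1,\ldots,b_{k-1}$. Choose them so
that $\omega(y)+\sum_{c\in C}\omega(c)$ is largest. If $y\in C$, then
Lemma \ref{exchange}(ii) with $c=y$ gives another choice, for which this
quantity changes by $\omega(x)+\omega(2y-x)-2\omega(y)$. That is
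impossible by \eqref{convex}. So $y+b_k=y\notin C$, and pairing $y$ with
$b_k$ completes the matching.

Finally we show that (iv) implies (iii). If (iii) fails, then $A$ contains
$z-d$, $z$ and $z+d$ for some $z$ and some $d\ne0$. If $d$ has order $2$
or $3$, these elements make up the coset $z+\langle d\rangle$. If $d$ has
order $4$, then $\{z-d,z+d\}$ is a coset of the nontrivial subgroup
$\langle2d\rangle$. Neither can happen, since $A$ is coset-free.
\end{proof}

\end{document}
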